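\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\newtheorem{step}{Step}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\gdim}{\operatorname{gdim}}
\newcommand{\adim}{\operatorname{adim}}
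\newcommand{\edim}{\operatorname{edim}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ul}{\underline}

\begin{document}

\begin{center}
{\LARGE\bf The ergodic dimension of right-angled Artin groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We compute the ergodic dimension, in the sense of Gaboriau, of every right-angled Artin group. The answer is an explicit expression in the integral cohomology of the links of the defining flag complex, and it equals the geometric dimension of every essentially free probability measure preserving action. It follows that the Castelnuovo--Mumford regularity of the flag complex, in each characteristic, is a measure equivalence invariant of the group. We also obtain pairs of groups whose direct product has ergodic dimension smaller than the sum of the two ergodic dimensions by an arbitrarily large amount.
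\end{abstract}

\section{Introduction}

The geometric dimension of a countable group is the least dimension of a contractible complex on which it acts freely. In \cite{Ga02}, Gaboriau extended this notion to countable probability measure preserving (pmp) equivalence relations $\cR$, using measurable fields of contractible complexes. We denote it by $\gdim \cR$. The \emph{ergodic dimension} $\edim \Gamma$ of a countable group is the minimum of $\gdim \cR$ over the orbit equivalence relations of its essentially free pmp actions. It is invariant under measure equivalence.

The ergodic dimension can be much smaller than the geometric dimension of the group. It equals $1$ for all infinite amenable groups by \cite{OW80}, and it is at most $n-1$ for the fundamental group of a closed aspherical manifold of dimension $n \geq 2$ by \cite{CGMT21}. The usual lower bounds come from $L^2$-Betti numbers. If a subgroup of $\Gamma$ has nonzero $k$-th $L^2$-Betti number, then $\edim \Gamma \geq k$, and the inequality is strict if moreover $\beta_k^{(2)}(\Gamma) = 0$, see \cite{Ga02,GN21}. In this way one finds the values $n$ for $F_2^n$ and $n+1$ for $F_2^n \times \Z$.

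These two examples are right-angled Artin groups. For the right-angled Artin group $A_L$ of a general flag complex $L$, the $L^2$-Betti numbers were computed by Davis and Leary \cite{DL03}, and the mod $p$ homology growth by Avramidi, Okun and Schreve \cite{AOS21}. Chen \cite{Ch26} recently proved a proportionality theorem for mod $p$ $L^2$-Betti numbers under measure equivalence, which applies to these groups. Horbez and Huang \cite{HH22} classified up to measure equivalence those $A_L$ that have finite outer automorphism group. To our knowledge, the ergodic dimension of $A_L$ has not been determined. The obvious upper bound is the clique number $1 + \dim L$, but this is not a measure equivalence invariant.

We solve this problem for all $L$. In general, neither the clique number nor the bound from $L^2$-Betti numbers gives the right value.

For the upper bound, we filter the chain complex of the right-angled building of $A_L$ by the size of the stabilizers. This follows Bestvina's computation of the virtual cohomological dimension of Coxeter groups \cite{Be93}, with the difference that each infinite abelian stabilizer contributes one extra dimension, whatever its rank. For the lower bound, we show that a resolution of length $k$ for an action of $\Lambda \times \Z$ produces a homotopy that contracts the chain complex of $\Lambda$ in degree $k$, outside a set of small measure. This works over every field. We exclude such homotopies by means of the rank functions constructed in \cite{Ch26}.

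\subsection{Notation and conventions}

Throughout, $L$ is a nonempty finite flag complex. The group $A_L$ is generated by the vertices of $L$, with the relations that adjacent vertices commute. The empty set counts as a simplex, and $\Lk \emptyset = L$. A simplex $\sigma$ generates a free abelian subgroup $A_\sigma$, and $A_{\Lk \sigma} \times A_\sigma$ is a subgroup of $A_L$. The right-angled Artin group of the empty complex is trivial.

The letter $\F$ denotes a prime field, and $\K$ denotes $\Z$ or a prime field. For a finite simplicial complex $K$, put
$$c_\K(K) = \sup \{ k \mid \widetilde H^{k-1}(K;\K) \neq 0 \} \; .$$
So $c_\K(\emptyset) = 0$, and $c_\K(K) = -\infty$ if $K$ is $\K$-acyclic. Define
\begin{equation}\label{eq.def}
r_\K(L) = \max_{\sigma} c_\K(\Lk \sigma) \quad\text{and}\quad
d_\K(L) = \max \Bigl\{ c_\K(L) \, , \; 1 + \max_{\sigma \neq \emptyset} c_\K(\Lk \sigma) \Bigr\} \; .
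\end{equation}
We omit the subscript when $\K = \Z$. By the universal coefficient theorem, each of $c$, $r$ and $d$ is the maximum of its versions over the prime fields. Since a maximal simplex has empty link, $r_\K(L) \geq 0$ and $d_\K(L) \geq 1$.

By Hochster's formula \cite[Section 5.3]{BH93}, $r_\F(L)$ is the Castelnuovo--Mumford regularity of the Stanley--Reisner ring $\F[L]$. The number $r(L)$ is the virtual cohomological dimension of the right-angled Coxeter group of $L$, see \cite{CKV19}.

All probability spaces are standard, and invariant null sets are discarded without mention. A \emph{free action} always means an essentially free pmp action.

\subsection{The main results}

\begin{theoremletter}\label{thm.A}
The orbit equivalence relation of every free action of $A_L$ has geometric dimension $d(L)$. In particular,
$$\edim A_L = d(L) \; .$$
\end{theoremletter}

A graph product over $L$ of countably infinite amenable groups is orbit equivalent to $A_L$, see \cite{HH22}. So its ergodic dimension is $d(L)$ as well.

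The \emph{approximate dimension} $\adim \cR$, also introduced in \cite{Ga02}, is the least $k$ such that $\cR$ is an increasing union of subrelations of geometric dimension at most $k$.

\begin{theoremletter}\label{thm.B}
The orbit equivalence relation of every free action of $A_L$ has approximate dimension at least $r(L)$. If $r(L) \neq 2$, equality holds for some free action.
\end{theoremletter}

When $r(L) = 2$, we only show that the minimal approximate dimension is $2$ or $3$. This is the familiar gap in the Eilenberg--Ganea theorem. There is no such exception in Theorem \ref{thm.A}.

Theorem \ref{thm.A} is deduced from a computation of the cohomological dimension $\cd_\K \cR$, which we define in Section \ref{sec.modules}.

\begin{theoremletter}\label{thm.C}
If $\cR$ is the orbit equivalence relation of a free action of $A_L$, then $\cd_\K \cR = d_\K(L)$.
\end{theoremletter}

Keeping track of the characteristic gives the following invariants.

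\begin{corollaryletter}\label{cor.D}
Let $K$ and $L$ be nonempty finite flag complexes. If $A_K$ is measure equivalent to a subgroup of $A_L$, then $d_\F(K) \leq d_\F(L)$ and $r_\F(K) \leq r_\F(L)$ for every prime field $\F$. In particular, the regularity of $\F[L]$ is a measure equivalence invariant of $A_L$.
\end{corollaryletter}

Since $\edim \Z^2 = 1$, the ergodic dimension of a product can be one less than the sum for the factors. The defect is in fact unbounded, for the same reason that the product formula for covering dimension fails for Pontryagin surfaces.

\begin{corollaryletter}\label{cor.E}
For every $n \geq 1$, there are right-angled Artin groups $\Gamma$ and $\Lambda$ with
$$\edim \Gamma = \edim \Lambda = 3n \quad\text{and}\quad \edim(\Gamma \times \Lambda) = 5n+1 \; .$$
Moreover, $\cd_\Q \cR = 2n+1$ for all free actions of $\Gamma$ and of $\Lambda$.
\end{corollaryletter}

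\section{Modules and dimensions of countable equivalence relations}\label{sec.modules}

\subsection{Fields of complexes and of modules}

Let $\cR$ be a countable pmp equivalence relation on $(X,\mu)$. An \emph{$\cR$-set} is a standard Borel space $U$ with a countable-to-one Borel map to $X$ and a Borel action of the groupoid $\cR$ by bijections $U_y \to U_x$ between the fibers. It is \emph{free} if there is a Borel subset that meets every orbit exactly once. A free $\cR$-set is also free over every subrelation of $\cR$, because a Borel subrelation of a smooth countable Borel equivalence relation is smooth.

An \emph{$\cR$-complex} is an equivariant Borel field of simplicial complexes whose vertices form a free $\cR$-set. Following \cite{Ga02}, $\gdim \cR$ is the least dimension of an $\cR$-complex with contractible fibers. The ordered $j$-simplices of an $\cR$-complex form a free $\cR$-set, and the symmetric group acts freely on its space of orbits. So the $j$-simplices also form a free $\cR$-set and can be oriented in an equivariant Borel way.

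A \emph{$\K\cR$-module} is an $\cR$-set whose fibers are $\K$-modules, with Borel and equivariant operations. Morphisms are equivariant, fiberwise linear Borel maps. This is an abelian category with countable direct sums, in which exactness is checked fiberwise. Note that quotients are again standard, since the Lusin--Novikov theorem provides a Borel enumeration of the fibers.

We call a module \emph{free} if it is the linear span $\K[U]$ of a free $\cR$-set $U$. Free modules are projective: one chooses Borel lifts on a fundamental domain and extends them equivariantly. Every module $M$ is a quotient of the free module spanned by
$$\{(x,m) \mid m \in M_y \;\;\text{for some}\;\; (x,y) \in \cR\} \; .$$
So the usual comparison theorems for projective resolutions apply, and the groups $\Ext^j$ are defined.

\begin{definition}
The \emph{cohomological dimension} $\cd_\K \cR$ is the projective dimension of the constant module $\K$.
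\end{definition}

The following properties are immediate.
\begin{enumerate}
\item We have $\cd_\F \cR \leq \cd_\Z \cR \leq \gdim \cR$. Indeed, the chain complex of a contractible $\cR$-complex is a free resolution of $\Z$. Also, a projective resolution of $\Z$ splits in every fiber and so stays exact after tensoring with $\F$.
\item The numbers $\cd_\K$, $\gdim$ and $\adim$ do not increase when we pass to a subrelation.
\item The numbers $\cd_\K$ and $\gdim$ do not change when we restrict $\cR$ to a Borel set that meets every orbit. Indeed, this restriction is an equivalence between the categories of modules, and between the categories of complexes.
\end{enumerate}

\subsection{Modules coming from group actions}

Assume now that $\cR$ is the orbit equivalence relation of a free action $\Gamma \actson (X,\mu)$. A countable $\K\Gamma$-module $M$ gives the $\K\cR$-module $\ul{M} = X \times M$, with the diagonal action. This functor is exact and sends free modules to free modules. A morphism $f : \ul{M} \to \ul{N}$ is a Borel family of linear maps $f_x : M \to N$ satisfying
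\begin{equation}\label{eq.equiv}
f_x(g m) = g \, f_{g^{-1} x}(m) \quad\text{for all}\;\; g \in \Gamma , \; m \in M \; .
\end{equation}

\begin{lemma}\label{lem.amenable}
Let $\Gamma_0 \leq \Gamma$ be an amenable subgroup. There is an equivariant Borel field of forests with vertex set $\Gamma$ whose components are the cosets $g \Gamma_0$. In particular, $\ul{\K[\Gamma/\Gamma_0]}$ has projective dimension at most $1$.
\end{lemma}
\begin{proof}
By \cite{OW80}, the orbit equivalence relation of $\Gamma_0$ is hyperfinite. So it admits a treeing $T$. In the fiber over $x$, join $g$ and $h$ whenever $(g^{-1} x, h^{-1} x) \in T$. This field of forests has the required properties, and its chain complex is a free resolution of $\ul{\K[\Gamma/\Gamma_0]}$.
\end{proof}

\section{Chain homotopies outside a set of small measure}\label{sec.homotopy}

Fix a finite flag complex $K$, possibly empty, and a prime field $\F$. Put $\Lambda = A_K$. The Salvetti complex of $\Lambda$ is aspherical, see \cite{CD95}. Its universal cover is a cube complex with vertex set $\Lambda$, whose cellular chain complex $C$ is a free $\F\Lambda$-resolution of $\F$. The module $C_j$ has a basis of cubes $e_\sigma$, indexed by the simplices $\sigma$ of $K$ with $j$ vertices, and
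\begin{equation}\label{eq.salvetti}
\partial e_\sigma = \sum_{v \in \sigma} [\sigma : v] \, (v-1) \, e_{\sigma \setminus \{v\}} \; .
\end{equation}
Here $[\sigma:v] = \pm 1$ are the incidence numbers of the augmented simplicial chain complex of $K$. We write $n_j$ for the rank of $C_j$.

\begin{definition}\label{def.almost}
A free action $\Lambda \actson (X,\mu)$ is \emph{almost $\F$-contractible in degree $k$} if for every $\eps > 0$, there are morphisms $a : \ul{C}_k \to \ul{C}_{k+1}$ and $b : \ul{C}_{k-1} \to \ul{C}_k$ such that
$$\mu\bigl(\{ x \in X \mid (\partial a + b \partial)_x(e_\sigma) = e_\sigma \;\;\text{for all $\sigma$ with $k$ vertices}\}\bigr) > 1 - \eps \; .$$
\end{definition}

\subsection{Two sources of almost contractibility}

\begin{lemma}\label{lem.product}
Let $k \geq 0$ and let $\cR$ be the orbit equivalence relation of a free action $\Lambda \times \Z \actson (X,\mu)$. If $\cd_\F \cR \leq k$, the restricted action of $\Lambda$ is almost $\F$-contractible in degree $k$.
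\end{lemma}
\begin{proof}
Denote by $t$ the generator of $\Z$ and put $D = \bigoplus_{i \in \Z} t^i C$. This is a complex of free $\F[\Lambda \times \Z]$-modules. Since $t$ is central, multiplication by $t$ in every fiber is a chain automorphism $\tau$ of $\ul{D}$. The complex $E$ given by
$$E_j = \ul{D}_j \oplus \ul{D}_{j-1} \quad , \quad \partial(u,w) = (\partial u + (\tau - 1) w \, , \, -\partial w)$$
comes from the product of the Salvetti complex with a circle. So it is a free resolution of the constant $\F\cR$-module $\F$.

By assumption, $E$ is homotopy equivalent to a complex that vanishes in degree $k+1$. Hence there are morphisms $h : E_j \to E_{j+1}$ with $\partial h + h \partial = \id$ on $E_{k+1}$. Let $q$ be the projection onto the second summand, so that $q \partial = - \partial q$. Put
$$\alpha(w) = - q h(0,w) \quad\text{and}\quad \gamma(u) = q h(u,0) \; .$$
Applying $q(\partial h + h \partial)$ to elements of the form $(0,w)$, we get that
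$$\id = \partial \alpha + \alpha \partial + \gamma (\tau - 1) \quad\text{on}\;\; \ul{D}_k \; .$$
For $N \geq 1$, put $\nu_N = \sum_{i=-N}^{N-1} \tau^i$. Since $\nu_N$ commutes with $\partial$, it follows that
$$\nu_N = \partial \, \alpha \nu_N + \alpha \nu_N \, \partial + \gamma (\tau^N - \tau^{-N}) \quad\text{on}\;\; \ul{D}_k \; .$$

Denote by $\iota : \ul{C} \to \ul{D}$ and $\pi : \ul{D} \to \ul{C}$ the inclusion of, and the projection onto, the summand $i = 0$. These are $\Lambda$-equivariant chain maps with $\pi \nu_N \iota = \id$. Writing $s_N = \pi \alpha \nu_N \iota$, we find that
$$\id = \partial s_N + s_N \partial + \pi \gamma (\tau^N - \tau^{-N}) \iota \quad\text{on}\;\; \ul{C}_k \; .$$
It remains to show that for every basis element $e$ of $C_k$, the set
$$Y_m = \{x \in X \mid \pi \gamma_x(t^m e) \neq 0\}$$
satisfies $\mu(Y_m) \to 0$ as $|m| \to \infty$. By \eqref{eq.equiv}, we have $\gamma_x(t^m e) = t^m \gamma_{t^{-m} x}(e)$. Since $t$ preserves $\mu$, the set $Y_m$ has the same measure as the set of all $y$ such that $\gamma_y(e)$ has a nonzero component in $t^{-m} C_k$. For each $y$, this happens for only finitely many $m$. The conclusion follows by dominated convergence.
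\end{proof}

\begin{lemma}\label{lem.approx}
Let $k \geq 1$ and let $\cR$ be the orbit equivalence relation of a free action $\Lambda \actson (X,\mu)$. If $\adim \cR \leq k-1$, the action is almost $\F$-contractible in degree $k$.
\end{lemma}
\begin{proof}
Let $\cS \subset \cR$ be a subrelation that admits a contractible $\cS$-complex of dimension at most $k-1$. Let $U$ be the $\cR$-set whose fiber $U_x$ is the set of $\cS$-classes in the orbit of $x$. Inducing the given $\cS$-complex, we obtain an $\cR$-complex whose fiber over $x$ has one contractible component for every element of $U_x$. Its chain complex $P$ is a free resolution of $\F[U]$ with $P_k = 0$.

In the fiber over $x$, color the vertex $g \in \Lambda$ by the $\cS$-class of $g^{-1} x$. Let $C' \subset \ul{C}$ be spanned by the cubes whose vertices all have the same color. This is a subcomplex of free modules, and the other cubes span a complement in every degree.

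The coloring defines a morphism $H_0(C') \to \F[U]$, which lifts to a chain map $C' \to P$. The augmentation $\F[U] \to \F$ lifts to a chain map $P \to \ul{C}$. The composition of these two chain maps induces the same morphism $H_0(C') \to \F$ as the inclusion $C' \subset \ul{C}$. So it is homotopic to the inclusion, say by a homotopy $s$. Since $P_k = 0$, we have $(\partial s + s \partial)(w) = w$ for all $w \in C'_k$. Extend $s$ by zero on the other cubes.

Now let $\cS$ run through an increasing sequence with union $\cR$. Then the probability that all the finitely many cubes $e_\sigma$ belong to $C'_x$ tends to $1$.
\end{proof}

\subsection{An obstruction: counting ranks}

A \emph{Sylvester matrix rank function} on a unital ring assigns to every finite matrix $M$ a number $\rk M \geq 0$, such that $\rk 0 = 0$, $\rk 1 = 1$ and
\begin{align*}
& \rk (MN) \leq \min\{\rk M, \rk N\} \; , \\
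& \rk \begin{pmatrix} M & * \\ 0 & N \end{pmatrix} \geq \rk \begin{pmatrix} M & 0 \\ 0 & N \end{pmatrix} = \rk M + \rk N \; .
\end{align*}
These axioms imply that $\rk(M+N) \leq \rk M + \rk N$ and that
\begin{equation}\label{eq.nullity}
\rk(MN) \geq \rk M + \rk N - n \quad\text{if $M$ has $n$ columns.}
\end{equation}
In an $\F$-algebra, a matrix with entries in $\F$ has its usual rank.

We use the following result, which is the special case of \cite[Lemma 4.1]{Ch26} where the acting group is itself a right-angled Artin group.

\begin{theorem}[Chen]\label{thm.chen}
Let $\Lambda$ be a finitely generated right-angled Artin group, $\Lambda \actson (X,\mu)$ a pmp action and $\F$ a countable field. Then the algebraic crossed product $\cA = L^0(X,\F) \rtimes \Lambda$ admits a Sylvester matrix rank function with $\rk 1_Y = \mu(Y)$ for every measurable $Y \subset X$.
\end{theorem}

The diagonal rescaling in the next proof is the standard way to compute $L^2$-type homology of $A_K$; compare \cite{DL03,AOS21}.

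\begin{proposition}\label{prop.obstruction}
If a free action of $\Lambda = A_K$ is almost $\F$-contractible in degree $k$, then $\widetilde H^{k-1}(K;\F) = 0$.
\end{proposition}
\begin{proof}
Take $\rk$ as in Theorem \ref{thm.chen}. We first prove that $\rk(v-1) = 1$ for every vertex $v$ of $K$. Let $Y \subset X$ be such that $Y, vY, \ldots, v^N Y$ are disjoint, and let $p$ be the indicator function of $Y \cup \cdots \cup v^{N-1} Y$. Then $pvp$ is nilpotent, so that $p(v-1)p$ is invertible in $p \cA p$. Hence $\rk(v-1) \geq \rk p$. By the Rokhlin lemma, we can make $\rk p$ arbitrarily close to $1$.

Let $M_j$ be the $n_j \times n_{j-1}$ matrix of \eqref{eq.salvetti}, and let $B_j$ be the corresponding matrix of incidence numbers. Let $\Delta_j$ be the diagonal $n_j \times n_j$ matrix with entries $\prod_{v \in \sigma} (v-1)$. Since the vertices of a simplex commute, we have
$$M_j \Delta_{j-1} = \Delta_j B_j \; .$$
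By \eqref{eq.nullity}, we have $\rk \Delta_{j-1} = n_{j-1}$. A second application of \eqref{eq.nullity} then gives
\begin{equation}\label{eq.rank-bound}
\rk M_j \leq \rk (M_j \Delta_{j-1}) \leq \rk B_j \; .
\end{equation}

By \eqref{eq.equiv}, a morphism $f : \ul{C}_i \to \ul{C}_j$ is the same as a matrix of Borel maps $X \to \F\Lambda$, recording the coordinates of $f_x(e_\sigma)$. If only finitely many group elements occur in these maps, we obtain a matrix $M_f$ over $\cA$. For such morphisms, $M_{f' \circ f} = M_f M_{f'}$.

Fix $\eps > 0$ and take $a,b$ as in Definition \ref{def.almost}. Delete from their matrices all group elements outside a finite set $F \subset \Lambda$. As $F$ increases to $\Lambda$, the truncated morphisms eventually agree with $a$ and $b$ on any given element of any given fiber. So the inequality in Definition \ref{def.almost} still holds when $F$ is large. For these truncations, we can write
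$$1 = M_a M_{k+1} + M_k M_b + 1_Y Z$$
for some $n_k \times n_k$ matrix $Z$ over $\cA$ and some $Y \subset X$ with $\mu(Y) < \eps$. Taking ranks and using \eqref{eq.rank-bound}, we conclude that
$$\dim_\F \widetilde H^{k-1}(K;\F) = n_k - \rk B_{k+1} - \rk B_k \leq n_k \, \eps \; .$$
Since $\eps$ was arbitrary, the left hand side is zero.
\end{proof}

\section{The dimensions of right-angled Artin group actions}

Write $A = A_L$.

\subsection{The right-angled building and the upper bound}\label{subsec.building}

Let $\Sigma$ be the geometric realization of the poset of all cosets $g A_\sigma$, where $g \in A$ and $\sigma$ is a simplex of $L$. This is the right-angled building of $A$. It is contractible by \cite{Da98}. So its chain complex
$$P_j = \bigoplus_{\sigma_0 \subsetneq \cdots \subsetneq \sigma_j} \K[A/A_{\sigma_0}]$$
is a resolution of $\K$.

The summands with $|\sigma_0| \geq m$ form a subcomplex. The successive quotients of this finite filtration are direct sums of the complexes
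\begin{equation}\label{eq.pieces}
\K[A/A_\sigma] \otimes_\K Q^\sigma \; .
\end{equation}
Here $Q^\sigma$ is the augmented chain complex of the barycentric subdivision of $\Lk \sigma$, shifted up by one degree. It is a finite complex of finitely generated free $\K$-modules whose cohomology vanishes above degree $c_\K(\Lk \sigma)$. By the Smith normal form, $Q^\sigma$ is homotopy equivalent to such a complex that is concentrated in the degrees $0,\ldots,c_\K(\Lk \sigma)$. If $c_\K(\Lk \sigma) = -\infty$, it is contractible.

\begin{proposition}\label{prop.upper}
Let $\Gamma \leq A_L$ be any subgroup.
\begin{enumerate}
\item If $\cR$ is the orbit equivalence relation of a free action of $\Gamma$, then $\cd_\K \cR \leq d_\K(L)$.
\item If $\Gamma$ is the commutator subgroup of $A_L$, then $\Gamma$ has cohomological dimension at most $r(L)$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. As a $\K\Gamma$-module, $\K[A/A_\sigma]$ is free if $\sigma = \emptyset$. In all other cases, it is a countable direct sum of modules $\K[\Gamma/\Gamma_0]$ with $\Gamma_0$ abelian. So by Lemma \ref{lem.amenable}, the $\K\cR$-module $\ul{\K[A/A_\sigma]}$ has projective dimension at most $1$, and it is projective if $\sigma = \emptyset$.

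Let $N$ be a $\K\cR$-module and let $j > d_\K(L)$. We use the hyper-$\Ext$ groups of bounded complexes. By \eqref{eq.def} and the description of $Q^\sigma$, we have
$$\Ext^j\bigl(\ul{\K[A/A_\sigma]} \otimes_\K Q^\sigma , N\bigr) = 0 \quad\text{for every}\;\; \sigma \; .$$
The long exact sequences of the filtration give $\Ext^j(\ul{P},N) = 0$. Since $\ul{P}$ is a resolution of $\K$, this means that $\Ext^j(\K,N) = 0$.

2. The commutator subgroup meets every conjugate of $A_\sigma$ trivially. So all the modules $\Z[A/A_\sigma]$ are free over $\Z\Gamma$. The same argument, in the category of $\Z\Gamma$-modules, shows that $H^j(\Gamma,N) = 0$ for all $N$ and all $j > r(L)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.C}}

The inequality $\cd_\K \cR \leq d_\K(L)$ is Proposition \ref{prop.upper}. Since $\cd_\Z \cR \geq \cd_\F \cR$ and $d(L) = \max_\F d_\F(L)$, it suffices to prove the converse for a prime field $\F$.

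Let $\sigma$ be a simplex such that $k = c_\F(\Lk \sigma)$ is finite. By Proposition \ref{prop.obstruction}, the action of $A_{\Lk \sigma}$ is not almost $\F$-contractible in degree $k$.

First let $\sigma = \emptyset$. If we had $\cd_\F \cR < k$, the Salvetti resolution $\ul{C}$ of $A_L$ would be homotopy equivalent to a complex that vanishes in degree $k$. Then $\id = \partial a + b \partial$ on all of $\ul{C}_k$, which is impossible. So $\cd_\F \cR \geq k$.

Next let $\sigma \neq \emptyset$. Then $A_L$ contains $A_{\Lk \sigma} \times \Z$. By Lemma \ref{lem.product}, the orbit equivalence relation of this subgroup has cohomological dimension at least $k+1$ over $\F$. So $\cd_\F \cR \geq k+1$. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm.A}}

Put $d = d(L)$. By Theorem \ref{thm.C}, we have $\gdim \cR \geq \cd_\Z \cR = d$. If $d \geq 3$, the converse follows from Proposition \ref{prop.realize} in the appendix. The two remaining values require a direct construction.

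\begin{step}
If $d = 1$, then $\gdim \cR \leq 1$.
\end{step}
\begin{proof}
A flag complex in which all vertex links are simplices, possibly empty, is a disjoint union of simplices. Suppose that some vertex link of $L$ is not a simplex. Choose a nonempty simplex $\sigma$ that is maximal with the property that $\Lk \sigma$ is not a simplex. Then all vertex links of $\Lk \sigma$ are simplices. So $\Lk \sigma$ is disconnected, and $d \geq 2$. This contradicts our assumption.

So $L$ is a disjoint union of simplices, and $A_L$ is a free product of abelian groups. The orbit equivalence relation of every free factor admits a treeing, and the union of these is a treeing of $\cR$.
\end{proof}

\begin{step}
If $d = 2$, then $\gdim \cR \leq 2$.
\end{step}
\begin{proof}
We have $H^1(\Lk \sigma;\Z) = 0$ for all $\sigma \neq \emptyset$. Following \cite{Be93}, we construct a finite complex $B$ whose cells are labeled by simplices of $L$. We denote by $B_\sigma$ the union of the cells whose label contains $\sigma$. Then $B_\sigma \cap B_\rho = B_{\sigma \cup \rho}$, where the right hand side is empty if $\sigma \cup \rho$ is not a simplex.

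We treat the nonempty simplices in order of decreasing dimension, in such a way that each $B_\sigma$ is a tree. When we reach $\sigma$, the cells whose label strictly contains $\sigma$ form a graph. This graph is covered by the trees $B_{\sigma \cup \{v\}}$, where $v$ runs through the vertices of $\Lk \sigma$. All nonempty intersections of these trees are trees, and the nerve of the cover is $\Lk \sigma$. By the nerve theorem, the graph is homotopy equivalent to $\Lk \sigma$. So it is a forest, possibly empty. We add a new vertex and one edge from this vertex to each component, and we give the new cells the label $\sigma$.

Finally, let $B$ be the cone on the graph thus obtained, with the label $\emptyset$ on all new cells. Now every $B_\sigma$ is contractible, including $B_\emptyset = B$.

Let $\Sigma'$ be the quotient of $A \times B$ in which $(g,b)$ is identified with $(gh,b)$ whenever $b \in B_\sigma$ and $h \in A_\sigma$. It is covered by the subcomplexes $gB$. An intersection $g_0 B \cap \cdots \cap g_m B$ is nonempty if and only if all $g_0^{-1} g_i$ lie in one subgroup $A_\sigma$. In that case it equals $g_0 B_\sigma$ for the smallest such $\sigma$, and so it is contractible.

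The building $\Sigma$ has exactly the same description, with $B_\sigma$ replaced by the realization of the poset of simplices containing $\sigma$, which is a cone. So the two covers have the same nerve, and $\Sigma'$ is contractible.

The complex $\Sigma'$ has dimension at most $2$. All its cell stabilizers are abelian, and those of the $2$-cells are trivial. So Proposition \ref{prop.two} applies.
\end{proof}

This completes the proof of Theorem \ref{thm.A}. \hfill\qedsymbol

\subsection{Proof of Theorem \ref{thm.B}}

Put $r = r(L)$. For the lower bound we may assume that $r \geq 1$. Choose $\sigma$ and $\F$ such that $c_\F(\Lk \sigma) = r$. By Lemma \ref{lem.approx} and Proposition \ref{prop.obstruction}, the orbit equivalence relation of $A_{\Lk \sigma}$ has approximate dimension at least $r$. Hence so does that of $A_L$.

For the upper bound, let $A'$ be the commutator subgroup of $A$. Take free actions $A \actson X_0$ and $A/A' \actson X_1$, and let $\cR$ be the orbit equivalence relation of the diagonal action $A \actson X_0 \times X_1$. The orbit equivalence relation on $X_1$ is an increasing union of finite equivalence relations $\cF_n$. Let $\cR_n$ consist of the pairs in $\cR$ whose image in $X_1 \times X_1$ belongs to $\cF_n$. Then $\cR_n$ increases to $\cR$.

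Choose a Borel fundamental domain $Y_n$ for $\cF_n$. The set $X_0 \times Y_n$ meets every $\cR_n$-class, and the restriction of $\cR_n$ to this set is the orbit equivalence relation of a free action of $A'$. So $\gdim \cR_n$ is at most the geometric dimension of the group $A'$.

By Proposition \ref{prop.upper}, $A'$ has cohomological dimension at most $r$. By the theorems of Eilenberg--Ganea \cite{EG57} and Stallings--Swan \cite{Sw69}, its geometric dimension is at most $r$ if $r \neq 2$, and at most $3$ if $r = 2$. \hfill\qedsymbol

\subsection{Proofs of Corollaries \ref{cor.D} and \ref{cor.E}}

\begin{proof}[Proof of Corollary \ref{cor.D}]
Let $\Gamma \leq A_L$ be measure equivalent to $A_K$. Then $\Gamma$ and $A_K$ admit stably orbit equivalent free actions, see \cite{Fu11}. The two orbit equivalence relations have the same cohomological dimension over $\F$. By Theorem \ref{thm.C} and Proposition \ref{prop.upper}, we get $d_\F(K) \leq d_\F(L)$.

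Let $\widehat L$ be the cone on $L$, so that $A_{\widehat L} = A_L \times \Z$. The links of the simplices that do not contain the cone point are contractible. The links of the other simplices are exactly the links in $L$, including $L$ itself. Hence $d_\F(\widehat L) = r_\F(L) + 1$, and similarly for $K$. Since $A_K \times \Z$ is measure equivalent to $\Gamma \times \Z$, the first paragraph gives $r_\F(K) \leq r_\F(L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.E}]
For a prime $p$, attach a disc to a circle by a map of degree $p$. Let $L_p$ be a flag triangulation of this space that has a vertex in the interior of the disc. Then $c_\F(L_p)$ equals $3$ if $\F = \F_p$, and $-\infty$ otherwise. The link of a nonempty simplex has dimension at most $1$, and at least one such link is a circle. So
$$\max_{\sigma \neq \emptyset} c_\F(\Lk \sigma) = 2 \quad\text{for every}\;\; \F \; .$$

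Put $\Gamma = A_{L_2}^n$ and $\Lambda = A_{L_3}^n$. Direct products of groups correspond to joins of complexes. A link in a join is a join of links, and $c_\F$ is additive under joins.

For the $n$-fold join of $L_p$, it follows that $d_{\F_p} = 3n$, and that $d_\F = 2n+1$ for all other prime fields. The complex of $\Gamma \times \Lambda$ is acyclic over every field. The largest value of $c_\F$ on its links is $5n$ in characteristics $2$ and $3$, and $4n$ otherwise. So this complex has $d = 5n+1$. Theorems \ref{thm.A} and \ref{thm.C} now give all the statements.
\end{proof}

\appendix
\section{From resolutions to contractible complexes}

The two results below are measurable versions of classical constructions, see \cite{EG57} and \cite[Chapter VIII]{Br82}. We include the proofs because we need the exact dimensions.

Fix a free action $\Gamma \actson (X,\mu)$ with orbit equivalence relation $\cR$. We always attach cells along simplicial maps defined on triangulated spheres. In each fiber there are only countably many such maps, so they can be chosen in a Borel way. We make these choices on a fundamental domain and extend them equivariantly. Replacing each cell by a simplicial mapping cone, we obtain $\cR$-complexes of the same dimension and the same fiberwise homotopy type.

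\begin{proposition}\label{prop.realize}
If $d \geq 3$ and $\cd_\Z \cR \leq d$, then $\gdim \cR \leq d$.
\end{proposition}
\begin{proof}
Let $W$ be the $(d-1)$-skeleton of a countable contractible simplicial complex with a free $\Gamma$-action. View $W$ as a constant $\cR$-complex, and put $Z = H_{d-1}(W)$. We have the exact sequence of $\Z\cR$-modules
$$0 \to Z \to C_{d-1}(W) \to \cdots \to C_0(W) \to \Z \to 0 \; .$$
Since $\cd_\Z \cR \leq d$, the module $Z$ is projective. So it is a direct summand of a free module. Let $\Z[U]$ be the direct sum of countably infinitely many copies of that free module. Then $Z \oplus \Z[U] \cong \Z[U]$.

Choose an equivariant map from $U$ to the vertices of $W$, and wedge a $(d-1)$-sphere onto $W$ for every element of $U$. The resulting $\cR$-complex $W'$ has $(d-2)$-connected fibers, and $H_{d-1}(W') \cong \Z[U]$. Since $d - 1 \geq 2$, the Hurewicz theorem shows that each basis element of $H_{d-1}(W')$ is represented by a map from a sphere. Attach a $d$-cell along such a map for every basis element. The fibers of the new complex are simply connected and acyclic, hence contractible.
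\end{proof}

\begin{proposition}\label{prop.two}
Suppose that $\Gamma$ acts without inversions on a countable contractible simplicial complex $W$ of dimension at most $2$. If all vertex stabilizers are amenable and all $2$-cells have trivial stabilizer, then $\gdim \cR \leq 2$.
\end{proposition}
\begin{proof}
Choose a representative $c_0$ in every orbit of vertices and of edges. For $c = g c_0$, Lemma \ref{lem.amenable} provides a tree $T_{c,x}$ with vertex set $g \operatorname{Stab}(c_0)$, depending on $(c,x)$ in an equivariant Borel way.

For every edge $c$ and each of its endpoints $c'$, choose a map from the vertices of $T_{c,x}$ to those of $T_{c',x}$. We can do this equivariantly and independently of $x$, because the stabilizer of $c$ acts freely on the first vertex set. Extend these maps to the edges using geodesics.

Take the disjoint union of the trees $T_{c',x}$ over all vertices $c'$. For every edge $c$, glue in the cylinder $T_{c,x} \times [0,1]$ along the two maps just defined. After subdivision, we obtain an $\cR$-complex $W'$ of dimension at most $2$. Since all the trees are contractible, the natural projection of $W'_x$ onto the $1$-skeleton $W^{(1)}$ is a homotopy equivalence.

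For a representative of each orbit of $2$-cells of $W$, choose in a Borel way an edge loop in $W'_x$ whose projection is freely homotopic in $W^{(1)}$ to the boundary of that cell. Since $\Gamma$ acts freely on the $2$-cells, we can extend this choice equivariantly. Attaching a disc along each of these loops gives an $\cR$-complex of dimension at most $2$ whose fibers are homotopy equivalent to $W$.
\end{proof}

\end{document}
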